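\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{inclaim}{Claim}[theorem]

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Zero}{\operatorname{Z}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\amb}{\operatorname{amb}}
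\newcommand{\abphom}{\operatorname{B}_{\mathrm{hom}}}

\title{Noether--Lefschetz conditions below the middle dimension\\ and degree-restricted strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gesmundo, Ghosal, Ikenmeyer and Lysikov obtain lower bounds for algebraic branching programs from divisibility of the degrees of subvarieties of a hypersurface. We prove two divisibility theorems for a very general hypersurface $X\subset\bbP^{n+1}$. Both hold in every large degree $d$, prime degrees included.

First, for $d\ge n\ge 16$, every subvariety of $X$ of dimension at least $\frac n2-\frac12\log_2 n+2$ has degree divisible by $d$. This reaches unboundedly far below the dimensions seen by Hodge classes and by the Abel--Jacobi map. The integral Hodge conjecture fails in each of the corresponding codimensions above $\frac n2$.

Second, for odd $n$ and $d\ge 2n+1$, divisibility extends to topological cycles. Every $(n-1)$-cycle on a smooth projective variety of dimension at most $n-2$ mapping to $X$ has degree divisible by $d$. The bound $n-2$ is optimal.
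\end{abstract}

\section{Introduction}

Every layer of a homogeneous algebraic branching program (ABP) for a form $F$ gives a decomposition
\begin{equation}\label{eq:strength}
F=\sum_{i=1}^r G_iH_i
\end{equation}
in which all the $G_i$ have the same degree. Kumar~\cite{Kumar} bounds $r$ through the singular locus of the hypersurface $\Zero(F)$. Gesmundo, Ghosal, Ikenmeyer and Lysikov~\cite{GGIL} use instead that $\Zero(F)$ contains $\Zero(G_1,\dots,G_r)$. Their bound comes from a hypersurface on which all subvarieties of a given dimension have degree divisible by $d=\deg F$. They single out conditions of this kind in higher codimension as a hard problem, and refer to the conjectures of Griffiths and Harris~\cite{GH}. Superpolynomial circuit lower bounds have recently been announced (see the account in~\cite{Raz}). They use different methods and do not address this geometric problem, which is our subject.

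Let $X\subset\bbP^{n+1}$ be a very general hypersurface of degree $d$. Griffiths and Harris conjectured the case $n=3$ of the following statement. The general form is from Paulsen~\cite{Paulsen}.

\begin{conjecture}\label{conj}
If $d\ge 2n$, then every positive-dimensional subvariety of $X$ has degree divisible by $d$.
\end{conjecture}

For subvarieties of dimension greater than $\frac n2$ this follows from the Lefschetz hyperplane theorem. In dimension $\frac n2$ it is the Noether--Lefschetz theorem. Below $\frac n2$ there are integral Hodge classes of degree one, so the conjecture predicts a failure of the integral Hodge conjecture. In dimension $\frac{n-1}2$ one still has the Abel--Jacobi map, whose image is torsion by Green and Voisin~\cite{Green}. In smaller dimension the intermediate Jacobian is zero.

Koll\'ar~\cite{Kollar} obtained the first divisibility results below the middle dimension, by specializing $X$ to a singular hypersurface. Paulsen~\cite{Paulsen} refined this to prove Conjecture~\ref{conj} for a set of degrees of positive density, all of whose prime power factors are $O(d^{1/n})$. He notes that for prime $d$ even the failure of the integral Hodge conjecture is open. For the inequality $\deg Z\ge d$, which is weaker than divisibility, see~\cite{CCZ} and the references there.

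Our results have no arithmetic condition on $d$.

\begin{theorem}\label{thm:degrees}
Let $k\ge1$, $n\ge 2^{k+2}+k-6$ and $d\ge 2^{k+2}-1$. On a very general hypersurface $X\subset\bbP^{n+1}$ of degree $d$, every subvariety of dimension at least $\frac{n-k}{2}$ has degree divisible by $d$.

Consequently, in every codimension $c$ with $\frac n2<c\le\frac{n+k}2$, the group of integral Hodge classes modulo algebraic classes is $\bbZ/d$.
\end{theorem}

The choice $k=\lfloor\log_2n\rfloor-3$ gives the statement in the abstract. The same proof yields a sharp result for cycles that need not be algebraic. We write $h$ for the hyperplane class.

\begin{theorem}\label{thm:support}
Let $n\ge3$ be odd, let $d\ge 2n+1$, and let $X\subset\bbP^{n+1}$ be very general of degree $d$. Let $f\colon W\to X$ be a morphism from a smooth projective variety of dimension at most $n-2$. Then $f^*h^{(n-1)/2}$ is divisible by $d$ in $H^{n-1}(W,\bbZ)$ modulo torsion.
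\end{theorem}

The conclusion is false when $W$ is a smooth hyperplane section, since such a $W$ carries an $(n-1)$-cycle of degree one. Hence the generator of $H^{n+1}(X,\bbZ)$ has strong coniveau exactly $1$ in the sense of~\cite{BO2}, although $d$ times this generator is algebraic of codimension $\frac{n+1}2$. For $n=3$ both theorems reduce to the degree statement of Griffiths and Harris for $d\ge7$. Our concern is with what happens in higher dimension.

Both theorems follow from Theorem~\ref{thm:key}, a divisibility statement on products $X\times Y$, where $Y$ is an arbitrary variety of small dimension that may vary with $X$. Nori's connectivity theorem~\cite{Nori} determines the rational class of a cycle over a one-parameter family, up to classes supported on degenerate fibres. We construct an integral homology class of degree one on which these boundary terms vanish. It is built from tori that collapse at a normal crossing point. To prove Theorem~\ref{thm:degrees} we specialize to $F_1+\dots+F_k$, with the $F_i$ in disjoint sets of variables, and apply Theorem~\ref{thm:key} once for each summand. The role of $Y$ is played by the \emph{total space} of the family of the smaller summands.

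Several ingredients have precedents. Bloch and Esnault~\cite{BE} used degenerations and monodromy to bound the coniveau of torsion classes. Benoist and Ottem~\cite{BO1} and Shen~\cite{Shen} obstructed the integral Hodge conjecture by the behaviour of vanishing cycles under ramified base change. Engel, de Gaay Fortman and Schreieder~\cite{EGFS} did so for abelian varieties using maximal degenerations. Adding variables to move a divisibility statement to higher dimension is the idea of~\cite{GGIL}, and we use their lemma in the last step.

We do not prove Conjecture~\ref{conj}. In particular, the case of curves on hypersurfaces of prime degree and dimension at least $4$ remains open. The consequences for ABPs, given in Section~\ref{sec:abp}, refine the method of~\cite{GGIL} but are only of order $Nd$ for forms in $N$ variables.

\section{Preliminaries}

We work over $\bbC$. Cohomology has rational coefficients unless stated otherwise. A rational class is \emph{integral} if it takes integer values on integral homology. A form is \emph{very general} if its coefficients are algebraically independent over $\bbQ$.

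\subsection{Specialization and adding variables}

\begin{lemma}\label{lem:special}
Suppose that a very general hypersurface of degree $d$ in $\bbP^{n+1}$ contains a subvariety $Z$. Let $S_0$ be an irreducible variety parametrizing nonzero forms of degree $d$. Then there is a nonempty \'etale $S\to S_0$ over which the hypersurfaces contain a flat family of subschemes with the Hilbert polynomial of $Z$.
\end{lemma}
\begin{proof}
The relative Hilbert scheme is defined over $\bbQ$ and is proper over the space of hypersurfaces. Its image contains a very general point, so it is everything. Take a closed point of its fibre over the generic point of $S_0$ and spread it out.
\end{proof}

\begin{lemma}[{\cite[Section 3.3]{GGIL}}]\label{lem:cone}
Let $F$ be a form of degree $d\ge2$, let $a\le\dim\Zero(F)$, and let $y,z$ be new variables. If every $a$-dimensional subvariety of $\Zero(F)$ has degree divisible by $d$, then so does every $(a+1)$-dimensional subvariety of $\Zero(F+yz^{d-1})$.
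\end{lemma}

\subsection{Classes that extend to a compactification}

Our induction divides cycle classes by $d$, so it needs a group larger than the group of cycle classes. All compactifications are smooth and projective.

\begin{definition}
For $\overline U$ smooth and projective, let $A^i(\overline U)\subset H^{2i}(\overline U)$ consist of the integral classes that are rational linear combinations of classes of subvarieties. For $U$ smooth and quasi-projective, let $A^i(U)\subset H^{2i}(U)$ be the image of $A^i(\overline U)$, where $\overline U$ is a compactification of $U$.
\end{definition}

Any two compactifications are dominated by a third. Pullback and pushforward along birational morphisms preserve both conditions in the definition. Hence $A^i(U)$ does not depend on $\overline U$. It contains the classes of integral algebraic cycles and is preserved by pullback. Restriction to a dense open subset is surjective on $A^i$.

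\begin{theorem}[Deligne {\cite[Cor.~8.2.8]{HodgeIII}}]\label{thm:gysin}
Let $\overline U$ be a compactification of $U$ whose boundary is a divisor. For each boundary component $E$, choose a resolution $\widetilde E\to E$. Then the kernel of $H^q(\overline U)\to H^q(U)$ is the sum of the images of the Gysin maps $H^{q-2}(\widetilde E)\to H^q(\overline U)$.
\end{theorem}

\subsection{The universal hypersurface}\label{sec:universal}

Fix $c\ge2$ and put
\[
m=2c-1,\qquad P=\bbP^{m+1},\qquad d\ge 2m+1 .
\]
Let $B$ be the variety of forms of degree $d$ that define smooth hypersurfaces in $P$. For a morphism $T\to B$, write $\pi\colon\cX_T\to T$ for the induced family, $X_t$ for its fibres, and $\cH=R^m\pi_*\bbQ$.

\begin{theorem}[Nori~\cite{Nori}; the bound on $d$ is from~\cite{VoisinNori}]\label{thm:nori}
If $T$ is quasi-projective and $T\to B$ is a smooth morphism, then $H^i(P\times T,\cX_T;\bbQ)=0$ for $i\le 2m$.
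\end{theorem}

We also need Lefschetz theory with integer coefficients; see~\cite{Lamotke} and~\cite[Ch.~2--3]{VoisinII}. Let $X$ and $X_\infty$ be smooth members of a Lefschetz pencil. The singular members give loops $g_i$, thimbles $\Delta_i\in H_{m+1}(P,X;\bbZ)$ and vanishing cycles $\delta_i=\partial\Delta_i$. They have the following properties.
\begin{itemize}
\item[(L1)] The $\Delta_i$ generate $H_{m+1}(P,X;\bbZ)$. Since $m$ is odd, the $\delta_i$ therefore generate $H_m(X,\bbZ)$.
\item[(L2)] For $\Gamma\in H_{m+1}(P,X;\bbZ)$ one has $g_i\Gamma=\Gamma\pm\langle\partial\Gamma,\delta_i\rangle\Delta_i$.
\item[(L3)] Up to sign, the $\delta_i$ are conjugate under the group generated by the $g_i$.
\end{itemize}
For (L1), recall that the thimbles generate $H_{m+1}(P\setminus X_\infty,X\setminus X_\infty;\bbZ)$. This group surjects onto $H_{m+1}(P,X;\bbZ)$, because the next term of the Gysin sequence is $H_{m-1}(X_\infty,X\cap X_\infty;\bbZ)=0$.

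\section{Divisibility of degrees on very general hypersurfaces}

We keep the notation of Section~\ref{sec:universal}.

\subsection{A curve of hypersurfaces with enough vanishing tori}\label{sec:tori}

Let $F\in B$ be very general. Choose a Lefschetz pencil $\Lambda(\tau)=F+(\tau-3)F'$ with $F'\in B$. Rescale $F'$ so that all singular members satisfy $|\tau-3|<1$. Put
\[
F_0=x_0x_1\cdots x_m\,(x_{m+1}-x_0-\dots-x_m)\,x_{m+1}^{\,d-m-2}.
\]
Let $\varepsilon>0$. By Runge's theorem there is a polynomial $G(\tau)$, with values in forms of degree $d$, such that
\begin{itemize}
\item $G(\tau)$ is within $\varepsilon$ of $x_{m+1}^d$ for $|\tau|\le1$;
\item $G(\tau)$ is within $\varepsilon$ of $(F_0-\Lambda(\tau))/\tau$ for $|\tau-3|\le1$, with equality at $\tau=3$.
\end{itemize}
Let $\phi(\tau)=F_0-\tau G(\tau)$ and $C_0=\phi^{-1}(B)\subset\bbA^1$. Then $\phi(3)=F$. In the affine coordinates $z_i=x_i/x_{m+1}$, the hypersurface $X_\tau=\Zero(\phi(\tau))$ has the equation
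\begin{equation}\label{eq:local}
z_0z_1\cdots z_m\,(1-z_0-\dots-z_m)=\tau\, g(\tau,z).
\end{equation}
Here $g$ is a polynomial that tends to $1$ as $\varepsilon\to0$, uniformly for $|\tau|\le1$ and $z$ bounded.

Let $r=1/(2m+2)$ and let $\bbD\subset P$ be the polydisc $|z_0|,\dots,|z_m|\le r$. We may assume $|g|\le\frac32$ on $\bbD$ for $|\tau|\le1$. Suppose that $0<\rho\le r$, that $0<|\tau|<r\rho^m/4$, and that $|z_1|=\dots=|z_m|=\rho$. By Rouch\'e's theorem, \eqref{eq:local} then has exactly one solution $z_0$ with $|z_0|<r$, and this solution is simple. These solutions form a real $m$-dimensional torus
\[
T_{\tau,\rho}\subset X_\tau\cap\bbD .
\]
A chain in $\bbD$ bounding this torus defines a class $\Gamma_\tau\in H_{m+1}(P,X_\tau;\bbZ)$. The tori vary continuously with $(\tau,\rho)$. So $\Gamma_\tau$ does not depend on $\rho$, and it is flat in $\tau$.

\begin{lemma}\label{lem:generate}
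The following holds if $\varepsilon$ is small enough. Let $C_0'\subset C_0$ be Zariski open, let $b\in C_0'$, and let $\tau\in C_0'$ be close to $0$. Then the parallel transports of $\Gamma_\tau$ along paths in $C_0'$ from $\tau$ to $b$ generate $H_{m+1}(P,X_b;\bbZ)$.
\end{lemma}
\begin{proof}
Paths can be moved off finitely many points. So it suffices to treat $C_0'=C_0$, $b=3$ and a single small $\tau$.

First take $g=1$ and fix a small real $\tau_0>0$. The left side of~\eqref{eq:local} is strictly log-concave on the open real simplex $z_i>0$, $\sum z_i<1$, and it vanishes on the boundary. Its level set of value $\tau_0$ in the simplex is therefore a smooth $m$-sphere $S$. This sphere meets $T_{\tau_0,r}$ in exactly one point, where $z_1=\dots=z_m=r$. In the local coordinates $z_1,\dots,z_m$, the tangent spaces of $S$ and $T_{\tau_0,r}$ there are the real and the imaginary subspace. So the intersection is transversal.

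Both $S$ and $T_{\tau_0,r}$ are compact and lie in the smooth locus of the hypersurface. Hence they persist, with intersection number $\pm1$, for small $\varepsilon$ and for $\tau\in C_0$ near $\tau_0$. Let $\Gamma$ be a transport of $\Gamma_\tau$ to $b=3$. Then $\partial\Gamma$ has intersection number $1$ with some integral class. By (L1), the integers $\langle\partial\Gamma,\delta_l\rangle$ have greatest common divisor $1$.

For small $\varepsilon$, each loop $g_i$ of the pencil $\Lambda$ is homotopic in $B$ to a loop in $C_0$. So the subgroup $M$ generated by all transports of $\Gamma_\tau$ is stable under the $g_i$. Given $i$ and $l$, use (L3) to choose $\gamma$ in the group generated by these loops with $\gamma\delta_l=\pm\delta_i$. By (L2),
\[
g_i\gamma\Gamma-\gamma\Gamma=\pm\langle\partial\Gamma,\delta_l\rangle\,\Delta_i\in M .
\]
Varying $l$ gives $\Delta_i\in M$ for every $i$. We conclude by (L1).
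\end{proof}

We call $C_0\to B$, for such an $\varepsilon$, a \emph{test curve} through $F$.

\subsection{Nori's theorem with coefficients}

For a smooth variety $T\to B$ and $\zeta\in H^*(\cX_T)$, define the \emph{ambient part}
\[
\amb(\zeta)=\frac1d\sum_{i=0}^m h^i\cdot\pi^*\pi_*(h^{m-i}\zeta).
\]
The class of $\cX_T$ in $P\times T$ is $dh$. Hence $\pi_*h^i$ equals $d$ for $i=m$ and is zero otherwise. The maps $h^i$ and $\frac1d\pi_*(h^{m-i}\,\cdot\,)$ thus split off $\bigoplus_{i=0}^m\bbQ[-2i]$ from $R\pi_*\bbQ$. Since $m$ is odd, the complement is $\cH[-m]$. It follows that $\amb$ is a projector on $H^q(\cX_T)$ with kernel $H^{q-m}(T,\cH)$, compatibly with base change.

If $T\to B$ is smooth, then by Theorem~\ref{thm:nori} every class of degree at most $2m-1$ on $\cX_T$ comes from $P\times T$. Such a class is fixed by $\amb$. Therefore
\begin{equation}\label{eq:nori}
H^i(T,\cH)=0\qquad\text{for } i\le m-1 .
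\end{equation}

\begin{proposition}\label{prop:ambient}
Let $C$ be a smooth connected curve with a nonconstant morphism to a test curve. Let $\cY\to C$ be smooth and projective of relative dimension $e\le m-2$. Let $\zeta$ be the class of an algebraic cycle with rational coefficients on $\cX_\cY=\cX_C\times_C\cY$. Then $\zeta=\amb(\zeta)$ after replacing $C$ by a nonempty open subset.
\end{proposition}
\begin{proof}
The curve, the family and the cycle are defined over a finitely generated subring of $\bbC$. Spreading out over this ring gives a smooth integral $\bbQ$-variety $T\to B$, a smooth projective family $f\colon\cY_T\to T$, and a cycle on $\cX_{\cY_T}$. The original data are pulled back along a morphism $C\to T$, which sends the generic point to the generic point.

The test curve passes through a very general point, so $T\to B$ is dominant. After shrinking $T$ and $C$, we may assume that $T\to B$ is smooth and that $C$ is affine. We now extend scalars to $\bbC$.

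The composite $\cY_T\to B$ is smooth, so~\eqref{eq:nori} applies to $\cY_T$. By Deligne's decomposition theorem~\cite{Deligne68}, the group $H^a(T,\cH\otimes R^if_*\bbQ)$ is a direct summand of $H^{a+i}(\cY_T,\cH)$. It therefore vanishes for $a\le1$ and $i\le m-2$. By hard Lefschetz, every nonzero $R^if_*\bbQ$ is isomorphic to one with $i\le e\le m-2$. So the vanishing holds for $a\le1$ and all $i$.

Thus every class in $H^*(\cY_T,\cH)$ lies in the second step of the Leray filtration over $T$. That step is zero over an affine curve. In particular, $\zeta-\amb(\zeta)$ vanishes over $C$.
\end{proof}

\subsection{Divisibility on products}

\begin{theorem}\label{thm:key}
Let $C$ be a smooth connected curve with a nonconstant morphism to a test curve. Let $\cY\to C$ be smooth and projective, with connected fibres of dimension $e\le m-2$. Let $a\ge0$ satisfy $c+a-1>e$, and let $\zeta\in A^{c+a}(\cX_C\times_C\cY)$. Then for every $b\in C$,
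\[
\frac1d\,\pi_*\bigl(h^{c-1}\cdot\zeta|_{X_b\times Y_b}\bigr)\in A^a(Y_b).
\]
\end{theorem}
\begin{proof}
The displayed class is a rational combination of cycle classes, so we have to show that it is integral. This property is locally constant in $b$. We may therefore shrink $C$ and replace it by a finite cover.

Let $\overline C$ be the smooth completion of $C$, and let $\Sigma\subset\overline C$ be the set of points over $\tau=0$. By Proposition~\ref{prop:ambient} and semistable reduction~\cite{KKMS}, we may assume the following.
\begin{itemize}
\item The curve $C$ is finite \'etale over an open subset $C_0'\subset C_0$.
\item We have $\zeta=\amb(\zeta)$ on $\cW=\cX_C\times_C\cY$.
\item The family $\cY$ has a compactification $\overline\cY\to\overline C$ whose fibres over $\Sigma$ are reduced divisors with simple normal crossings.
\end{itemize}
Put $q=2c+2a$, so that
\begin{equation}\label{eq:range}
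q-2>2e .
\end{equation}

\begin{inclaim}\label{claim:model}
There is a compactification $\overline\cW$ of $\cW$ with morphisms to $P$ and to $\overline\cY$, and for each $p\in\Sigma$ a closed algebraic subset $\Phi_p$ of the fibre of $\overline\cW$ over $p$, such that:
\begin{enumerate}
\item[(a)] $\dim\Phi_p\le e$, and $\Phi_p$ maps to the centre of $\bbD$;
\item[(b)] the fibre over $p$ has normal crossings along $\Phi_p$;
\item[(c)] every neighbourhood of $\Phi_p$ contains $T_{\tau(b'),\rho}\times Y_{b'}$ for some $\rho$ and all $b'\in C$ close enough to $p$.
\end{enumerate}
\end{inclaim}
\begin{proof}[Proof of the claim]
Blow up $P\times\overline C$ along $\Zero(x_1\cdots x_m)\times\Sigma$, and let $\overline\cX$ be the closure of $\cX_C$ in the blow-up. Let $s$ be a local parameter at $p$, and write $\tau=s\theta$ with $\theta$ regular at $p$. In the chart $s=uz_1\cdots z_m$, equation~\eqref{eq:local} becomes
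\[
z_0(1-z_0-\dots-z_m)=u\,\theta\, g .
\]
So $\overline\cX$ is smooth at the origin $o_p$ of this chart. It has local parameters $v_0=u$, $v_1=z_1,\dots,v_m=z_m$ there, and $s=v_0\cdots v_m$. Every neighbourhood of $o_p$ contains the tori $T_{\tau,\rho}$ for which $\rho$ and $|s|/\rho^m$ are small enough.

Near a point over $o_p$, the fibre product $\overline\cX\times_{\overline C}\overline\cY$ has the equation $v_0\cdots v_m=y_1\cdots y_l$. Blow up the components of its special fibre one after another. This is the standard resolution of a product of semistable families~\cite{GS,Hartl}. The two charts of the blow-up of $(v_0,y_1)$ are
\[
v_0'v_1\cdots v_m=y_2\cdots y_l\quad(v_0=v_0'y_1),
\qquad
v_1\cdots v_m=y_1'y_2\cdots y_l\quad(y_1=y_1'v_0).
\]
Each has the same shape as before with one factor fewer, and the special fibre stays reduced. At the end every component is Cartier, so one side of each local equation has at most one factor. Thus, over a neighbourhood of $o_p$, we obtain a smooth variety on which $s$ is locally a product of distinct coordinates.

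All centres lie in the special fibres. Resolve the remaining singularities without changing the smooth locus, and call the result $\overline\cW$. Let $\Phi_p$ be the preimage of $o_p$.

Property (b) holds by construction, and (c) holds because $\overline\cW\to\overline\cX$ is proper. Since $s=v_0\cdots v_m$ is a product of distinct coordinates, the $v_i$ are, up to units, products of pairwise disjoint sets of coordinates. Hence $\Phi_p=\{v_0=\dots=v_m=0\}$ has codimension $m+1$ in $\overline\cW$. As $\dim\overline\cW=m+1+e$, this gives (a).
\end{proof}

Extend $\zeta$ to a class in $A^{c+a}(\overline\cW)$. Write $\overline\pi\colon\overline\cW\to\overline\cY$, and define
\[
\omega=\frac1d\sum_{i=0}^m h^i\times\overline\pi_*(h^{m-i}\zeta)\ \in\ H^q(P\times\overline\cY).
\]
We use the same letter for its pullback to $\overline\cW$. On $\cW$ we have $\zeta=\omega$. For $p\in\Sigma$, let $N_p\subset\overline\cY$ be the preimage of a small disc around $p$. We take the discs disjoint, and so small that $N_p$ retracts onto the fibre over $p$.

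\begin{inclaim}\label{claim:equal}
There are open neighbourhoods $O_p$ of $\Phi_p$, retracting onto $\Phi_p$ and mapping into $\bbD\times N_p$, such that $\zeta=\omega$ in the rational cohomology of
\[
\Omega=\cW\cup\bigcup_{p\in\Sigma}O_p .
\]
\end{inclaim}
\begin{proof}[Proof of the claim]
Let $E$ run over the components of $\overline\cW\setminus\cW$. By Claim~\ref{claim:model}(b), the normalization of $E$ is smooth over $\Phi_p$. So we can choose resolutions $\widetilde E\to E$ that are finite over a neighbourhood of each $\Phi_p$. By Theorem~\ref{thm:gysin}, the class $\zeta-\omega$ is a sum of Gysin images of classes $\beta_E\in H^{q-2}(\widetilde E)$.

The preimage of $\Phi_p$ in $\widetilde E$ is compact of complex dimension at most $e$. By~\eqref{eq:range}, $\beta_E$ vanishes on this preimage, and hence on a neighbourhood of it. Take for $O_p$ a sufficiently small regular neighbourhood of $\Phi_p$. Then each $\beta_E$ vanishes on the preimage of $\Omega$, which is the disjoint union of the preimages of the $O_p$. Gysin maps commute with restriction to open subsets, and the claim follows.
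\end{proof}

\begin{inclaim}\label{claim:cycle}
Let $b\in C$ and $\eta\in H_{2a}(Y_b,\bbZ)$. Then $[\bbP^c]\times\eta\in H_q(P\times\overline\cY,\bbZ)$ is the image of a class $\xi\in H_q(\Omega,\bbZ)$.
\end{inclaim}
\begin{proof}[Proof of the claim]
All homology in this proof is integral. Let $K=H_q(P\times\overline\cY,\Omega)$ be the relative homology of the map $\Omega\to P\times\overline\cY$. We have to show that $[\bbP^c]\times\eta$ maps to zero in $K$. For every $b'\in C$ there is a natural map
\[
\mu_{b'}\colon H_{m+1}(P,X_{b'})\otimes H_{2a}(Y_{b'})\longrightarrow K,
\]
and these maps are compatible with parallel transport along paths in $C$.

Let $b'$ be close to a point $p\in\Sigma$, and let $\eta'\in H_{2a}(Y_{b'})$. By Claim~\ref{claim:model}(c), the class $\mu_{b'}(\Gamma_{\tau(b')}\otimes\eta')$ comes from the middle term of the exact sequence
\[
H_q(\bbD\times N_p)\longrightarrow H_q(\bbD\times N_p,O_p)\longrightarrow H_{q-1}(O_p).
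\]
Both $N_p$ and $O_p$ retract onto compact algebraic sets of dimension at most $e$. By~\eqref{eq:range} the outer terms vanish. Hence $\mu_{b'}(\Gamma_{\tau(b')}\otimes\eta')=0$.

Now fix $\tau\in C_0'$ very close to $0$. By Lemma~\ref{lem:generate}, the image of $[\bbP^c]$ in $H_{m+1}(P,X_b)$ is an integer combination of transports of $\Gamma_\tau$ along paths in $C_0'$. Lift each of these paths to a path in $C$ ending at $b$. Each lift starts at a point $b'$ close to $\Sigma$. Transport $\eta$ backwards along the lift and apply the previous paragraph. This gives $\mu_b([\bbP^c]\otimes\eta)=0$.
\end{proof}

By Claims~\ref{claim:equal} and~\ref{claim:cycle}, and since $m-c=c-1$,
\[
\frac1d\bigl\langle\overline\pi_*(h^{c-1}\zeta),\eta\bigr\rangle
=\bigl\langle\omega,[\bbP^c]\times\eta\bigr\rangle
=\langle\zeta,\xi\rangle .
\]
The right side is an integer, because $\zeta$ is integral on $\overline\cW$. This holds for every $\eta$, which proves the theorem.
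\end{proof}

\subsection{Varieties mapping to a very general hypersurface}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Take $m=n$ and $X=\Zero(F)$. We may assume that $W$ is connected. Spread out $f\colon W\to X$ over $\bbQ$. This gives a variety $T\to B$, a smooth projective family $\cY_T\to T$ and a $T$-morphism $\cY_T\to\cX_T$, which specialize to $f$ at a $\bbQ$-generic point $t$ over $F$. Since $F$ is very general, $T\to B$ is smooth at $t$.

Let $C_0$ be a test curve through $F$. Then $T\times_BC_0\to C_0$ is smooth at $(t,3)$. So there is a smooth connected curve $C$ through this point that is \'etale over $C_0$. Let $\cY\to C$ be the induced family.

The graph of $\cY\to\cX_C$ has codimension $m=c+(c-1)$ in $\cX_C\times_C\cY$. Apply Theorem~\ref{thm:key} to its class $\zeta$, with $a=c-1$. The hypotheses hold because $e=\dim W\le m-2$. Over $t$ we have $\pi_*(h^{c-1}\zeta)=f^*h^{c-1}$. Hence $\frac1df^*h^{c-1}$ is integral.
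\end{proof}

\subsection{Sums of forms in disjoint variables}

Fix $k\ge1$ and $d\ge2^{k+2}-1$. For $1\le i\le k$ put
\[
c_i=2^i,\qquad m_i=2c_i-1,\qquad \sigma_i=c_1+\dots+c_i=2^{i+1}-2 ,
\]
and let $\sigma_0=0$. Then $d\ge 2m_i+1$. Choose a test curve $C_i$ of forms of degree $d$ in $m_i+2$ variables, using disjoint sets of variables for different $i$. Let $\cX_i\to C_i$ be the family of hypersurfaces, with hyperplane class $h_i$.

Let $0\le j\le k$, and let $S$ be connected and \'etale over $C_1\times\dots\times C_j$. Write $\cV_S\to S$ for the pullback of $\cX_1\times\dots\times\cX_j$. Its total space has dimension $\sum_{i\le j}(m_i+1)=2\sigma_j$. For $\zeta\in A^{\sigma_j}(\cV_S)$ put
\[
I(\zeta)=\int_{V_s}\zeta\cdot h_1^{c_1-1}\cdots h_j^{c_j-1},
\]
where $V_s$ is any fibre of $\cV_S\to S$.

\begin{proposition}\label{prop:product}
The integer $I(\zeta)$ is divisible by $d^{\,j}$.
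\end{proposition}
\begin{proof}
We use induction on $j$. The case $j=0$ is trivial. Let $j\ge1$, and let $\cV'\to S$ be the pullback of $\cX_1\times\dots\times\cX_{j-1}$.

Compactify $\cV'$ over the completion of $C_j$, take the Stein factorization, and apply generic smoothness. After shrinking $S$, we obtain a curve $C$ that is \'etale over $C_j$, a morphism $S\to C$, and a smooth projective family $\cY\to C$ with connected fibres that contains $\cV'$ as a dense open subset. For general $b\in C$, the fibre $S_b$ is connected and \'etale over $C_1\times\dots\times C_{j-1}$, and $Y_b$ is a compactification of $\cV_{S_b}$. In particular,
\[
e=\dim Y_b=2\sigma_{j-1}.
\]

The variety $\cV_S$ is a dense open subset of $\cX_j\times_{C_j}\cY$. So $\zeta$ extends to a class in $A^{c_j+a}(\cX_j\times_{C_j}\cY)$, with $a=\sigma_{j-1}$. Since $c_j=\sigma_{j-1}+2$, we have
\[
m_j-2=e+1\qquad\text{and}\qquad c_j+a-1=e+1 .
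\]
Thus Theorem~\ref{thm:key} applies, and
\[
\zeta'=\frac1d\,\pi_*\bigl(h_j^{c_j-1}\cdot\zeta|_{X_b\times Y_b}\bigr)\in A^{\sigma_{j-1}}(Y_b).
\]
Restrict $\zeta'$ to $\cV_{S_b}$. The projection formula gives $I(\zeta)=d\cdot I(\zeta')$, and $d^{\,j-1}$ divides $I(\zeta')$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}]
The $k$ sets of variables contain $2\sigma_k+k$ variables in total. Put
\[
n_k=2\sigma_k+k-2=2^{k+2}+k-6,\qquad a_k=\frac{n_k-k}2,\qquad \kappa=n_k-a_k=\sigma_k+k-1 .
\]
Intersecting a subvariety with general hyperplanes preserves its degree. So it suffices to consider subvarieties of the smallest dimension allowed in the theorem.

\emph{The case $n=n_k$.} Suppose that a very general hypersurface of dimension $n_k$ contains a subvariety of dimension $a_k$ and degree $\delta$. For $(F_1,\dots,F_k)\in C_1\times\dots\times C_k$, the hypersurface
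\[
X'=\Zero(F_1+\dots+F_k)\subset\bbP^{n_k+1}
\]
is smooth. By Lemma~\ref{lem:special}, over some connected \'etale $S\to C_1\times\dots\times C_k$, the family of these hypersurfaces carries an integral cycle $\mathcal Z$ of codimension $\kappa$ and fibre degree $\delta$. Since $2\kappa>n_k$, the space $H^{2\kappa}(X')$ is spanned by $h^\kappa$. So the class of $\mathcal Z$ on each fibre is $\frac\delta d h^\kappa$.

Let $\varpi\colon J\to\cV_S$ be the bundle of lines in $\bigoplus_i\mathcal O_{\cX_i}(-1)$. A point of $J$ is a line spanned by a vector $(w_1,\dots,w_k)$ with $F_i(w_i)=0$ for all $i$. This defines an $S$-morphism $\psi$ from $J$ to the family of the $X'$, and $\psi^*\mathcal O(1)=\mathcal O_J(1)$. Both varieties are smooth. Hence
\[
\zeta=\varpi_*\psi^*[\mathcal Z]
\]
is the class of an integral cycle of codimension $\kappa-(k-1)=\sigma_k$ on $\cV_S$.

The total Segre class of $\bigoplus_i\mathcal O(-1)$ is $\prod_i(1-h_i)^{-1}$; see~\cite[Ch.~3]{Fulton}. On a fibre we therefore have
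\[
\zeta|_{V_s}=\frac\delta d\sum_{l_1+\dots+l_k=\sigma_k}h_1^{l_1}\cdots h_k^{l_k}.
\]
Only the term with $l_i=c_i$ for all $i$ contributes to $I(\zeta)$. So $I(\zeta)=\frac\delta d\cdot d^k$, and Proposition~\ref{prop:product} shows that $d$ divides $\delta$.

\emph{The general case.} Write $n=n_k+2t+\epsilon$ with $t\ge0$ and $\epsilon\in\{0,1\}$. Let $F$ be a very general form of degree $d$ in $n_k+2$ variables, and put
\begin{equation}\label{eq:Q}
Q=F+\sum_{i=1}^ty_iz_i^{d-1}.
\end{equation}
By the first case and Lemma~\ref{lem:cone}, every subvariety of $\Zero(Q)$ of dimension $a_k+t$ has degree divisible by $d$.

The smallest dimension allowed in the theorem is $a_k+t+\epsilon$. Suppose that a very general $X$ contains a subvariety of this dimension and of degree $\delta$. By Lemma~\ref{lem:special}, every hypersurface of degree $d$ in $\bbP^{n+1}$ carries a cycle of this dimension and degree. If $\epsilon=0$, apply this to $\Zero(Q)$. If $\epsilon=1$, apply it to a hypersurface having $\Zero(Q)$ as a hyperplane section, and intersect the cycle with that hyperplane. In both cases $\Zero(Q)$ carries a cycle of dimension $a_k+t$ and degree $\delta$. Hence $d$ divides $\delta$.

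Finally, for $\frac n2<c\le n$ the group $H^{2c}(X,\bbZ)$ is generated by the Hodge class $\frac1dh^c$. For $c\le\frac{n+k}2$ we have shown that the algebraic classes are exactly the integer multiples of $h^c$. The quotient is $\bbZ/d$.
\end{proof}

\begin{remark}
The logarithm in Theorem~\ref{thm:degrees} comes from the hypothesis $e\le m-2$ in Theorem~\ref{thm:key}, which forces each summand to be larger than all earlier ones together. The graph of a hyperplane section shows that Theorem~\ref{thm:key} cannot be extended to $e=m-1$. A linear range would therefore need more information about $Y$ than its dimension.
\end{remark}

\section{Degree-restricted strength and algebraic branching programs}\label{sec:abp}

Let $F$ be a form of degree $d$ and let $0<j<d$. Following~\cite{GGIL}, $\str_j(F)$ is the least $r$ for which there is a decomposition~\eqref{eq:strength} into forms with $\deg G_i=j$. The least number of inner vertices of a homogeneous ABP for $F$ is denoted by $\abphom(F)$. It is shown in~\cite{GGIL} that
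\begin{equation}\label{eq:abp}
\abphom(F)\ge\sum_{j=1}^{d-1}\str_j(F).
\end{equation}
That paper uses divisibility of degrees only as a lower bound on degrees. Using the divisibility itself gives more.

\begin{proposition}\label{prop:strength}
Let $F$ be a form of degree $d$ in $N$ variables, and let $r\le N-1$. Suppose that every subvariety of $\Zero(F)$ of codimension $r$ in $\bbP^{N-1}$ has degree divisible by $d$. If $d$ does not divide $j^r$, then $\str_j(F)\ge r+1$.
\end{proposition}
\begin{proof}
Otherwise $F$ lies in an ideal $\langle G_1,\dots,G_r\rangle$ with $\deg G_i=j$, where some $G_i$ may be zero. Consider the section $(G_1,\dots,G_r)$ of $\mathcal O(j)^{\oplus r}$. Its localized top Chern class~\cite[Prop.~14.1]{Fulton} is a cycle class of codimension $r$ and degree $j^r$. It is supported on $\Zero(G_1,\dots,G_r)\subset\Zero(F)$, so $d$ divides $j^r$.
\end{proof}

\begin{corollary}
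Let $d\ge2^{k+2}-1$ be squarefree. Let $Q$ be the form~\eqref{eq:Q}, which has $N=n_k+2+2t$ variables. Then for all $0<j<d$,
\[
\str_j(Q)\ge\frac{N+k}2+1,\qquad\text{and}\qquad\abphom(Q)\ge(d-1)\Bigl(\frac{N+k}2+1\Bigr).
\]
\end{corollary}
\begin{proof}
Subvarieties of dimension $a_k+t$ have codimension $\frac{N+k}2$ in $\bbP^{N-1}$. Those in $\Zero(Q)$ have degree divisible by $d$, by the proof of Theorem~\ref{thm:degrees}. A squarefree $d$ divides no power of $j$ when $0<j<d$. Apply Proposition~\ref{prop:strength} and~\eqref{eq:abp}.
\end{proof}

The singular locus method never gives more than $\lceil N/2\rceil$ for a layer. The forms $Q$ exceed this for all $t$, with one fixed very general summand $F$.

\begin{remark}
Proposition~\ref{prop:strength} also determines the complexity of the main example $P_{n,d}=x_0^d+\sum_{i=1}^nx_{2i-1}x_{2i}^{d-1}$ of~\cite{GGIL} when $d$ is squarefree. It is proved there that the subvarieties of $\Zero(P_{n,d})$ of codimension $n$ in $\bbP^{2n}$ have degree divisible by $d$. So every inner layer has at least $n+1$ vertices. One path for each monomial attains this bound, and thus $\abphom(P_{n,d})=(d-1)(n+1)$.
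\end{remark}

\end{document}
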